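# The improbability of naked singularities in the gravitational collapse of a scalar field

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Penrose's conjecture of weak cosmic censorship [19] asserts that collapse from typical initial data produces no singularity which can be seen from far away. The reading of "typical" closest to the physical question is the probabilistic one, and Christodoulou poses the problem in these terms in [9]. If the data are drawn at random, is the chance of a naked singularity zero? We prove that it is, for a class of Gaussian measures on data of arbitrary size for the spherically symmetric system

$$(1.1)\qquad R_{ab}=2\partial_a\phi\,\partial_b\phi,\qquad \Box\phi=0 .$$

We also show that the chance of seeing strong gravity at a small scale $\ell$ is bounded by a power of $\ell$.

The theory of this system is due to Christodoulou. He solved the characteristic problem in [4], related the final mass to the presence of a black hole in [5], and gave a criterion for the formation of trapped spheres in [6]. Solutions of bounded variation were developed in [7], and naked singularities were constructed in [8].

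In [9] he proved that through each exceptional datum of bounded variation there passes a plane containing no other exceptional datum. The perturbations spanning this plane are placed at the sphere where the past light cone of the singularity meets the initial cone. The plane therefore depends on the datum, and the theorem gives no information about measure. That notions of genericity can disagree in questions of censorship is shown, in another setting, by Kehle [13].

The mechanism of [9], amplification by the blue-shift, has been made more robust by Liu and Li [17]. It has been extended to gravitational perturbations [16], to interior perturbations [15] and to charged fields [2]. Cicortas [11] has used it to prove censorship on an open dense set in $2+1$ dimensions with negative cosmological constant. Its effect depends on regularity [21]: Singh and Zheng [22], [23] obtain stability of some of the examples of [8] when the loss of smoothness is confined to a single sphere. We know of no earlier bound for the probability of a naked singularity in this model.

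As in [9], the datum is the function $\vartheta=r\,\partial\phi/\partial r$ on a future light cone $C_0^+$ with vertex at the center. We take

$$(1.2)\qquad \vartheta(r)=f(r)+a(1+r)^{-2}B(r).$$

Here $f$ is a given datum of any size, $a>0$ is arbitrary, and $B$ is a fractional Brownian motion of Hurst index $H$. We show that there is a universal $H_0>0$ such that the following hold for $0<H<H_0$.

*Almost surely, future null infinity is complete, and either no singularity forms or an apparent horizon issues from the first one* (Theorem 5.2).

*Outside an event of probability at most $C\ell^c$, no black hole of mass less than $\ell/2$ forms, and every sphere of radius $r<\ell$ visible from infinity has $2m/r\le r^\delta$* (Theorem 5.1).

The positive exponents $c,\delta$ depend only on $H$. The second statement holds uniformly when $B$ is smoothed at a scale $h\le\ell$. For the resulting *smooth* random data, naked singularities have probability $O(h^c)$. Choptuik's numerical scaling law [3] suggests that a power of $\ell$ is the right form for the bound.

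The constant $H_0$ is small, and we do not reach ordinary Brownian motion. Nor do we prove that the probability vanishes for a fixed measure on smooth data. The smooth form of the conjecture remains open.

The starting point of the proof is that the advanced time of the first singularity is a stopping time, so that the noise outside its past light cone is fresh. This alone is not enough. The blue-shift must be strong enough to bring the noise to unit size, and the noise inside the cone, which may be driving the collapse, is as rough as the noise outside. We prove that a cone with weak blue-shift ends at a regular vertex unless the amplified data inside it are of unit size. Gaussian concentration then shows that on a singular cone the fresh noise is amplified to unit size at a positive fraction of all scales. Each such scale gives a new chance of forming a horizon.

We use null coordinates $u,v$ increasing toward the future, such that the center is $u=v$, the cone $C_0^+$ is $u=0$, and $v=r$ on $C_0^+$. We call the curves $u=\text{const}$ outgoing rays and the curves $v=\text{const}$ ingoing rays. Put $\lambda=\partial_vr$ and $\nu=-\partial_ur$; these two letters have another meaning in [9]. We work where $\lambda,\nu>0$. With $m$ the Hawking mass, the metric is

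$$-4\kappa\lambda\nu\,du\,dv+r^2d\Sigma^2,\qquad \kappa=\frac1{1-\mu},\qquad \mu=\frac{2m}r .$$

Define

$$D_-=\frac r\nu\partial_u,\quad D_+=\frac r\lambda\partial_v,\quad \theta=D_+\phi,\quad\zeta=-D_-\phi,\quad \alpha=\theta+\phi,\quad\xi=\zeta+\phi .$$

Thus $D_\pm r=\pm r$, and $D_-$ is the derivative with respect to $-\log r$ along ingoing rays. The system (1.1) reads

$$(1.3a)\qquad D_-\lambda=-(\kappa-1)\lambda,\qquad D_+\nu=(\kappa-1)\nu,$$

$$(1.3b)\qquad D_-m=-\frac{r\zeta^2}{2\kappa},\qquad D_+m=\frac{r\theta^2}{2\kappa},$$

$$(1.3c)\qquad D_-\theta=(\kappa-1)\theta+\zeta,\qquad D_+\zeta=-(\kappa-1)\zeta-\theta .$$

It implies

$$(1.4a)\qquad D_-\log\kappa=\kappa-1-\zeta^2,\qquad D_+\log\kappa=1-\kappa+\theta^2,$$

$$(1.4b)\qquad D_-(\lambda\theta)=\lambda\zeta,\qquad D_+(\nu\zeta)=-\nu\theta,$$

$$(1.4c)\qquad D_-(\lambda\alpha)=-(\kappa-1)\lambda\phi,\qquad D_+(\nu\xi)=(\kappa-1)\nu\phi,$$

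and, with $b=(\kappa-1)\nu/r$,

$$(1.4d)\qquad \partial_u\log\lambda=-b,\qquad\partial_u\alpha=b\theta,\qquad D_+b=\frac\nu r\big(\kappa\theta^2-2(\kappa-1)\big).$$

We have $m\ge0$. Toward the future, $m,\lambda,\kappa\lambda$ are nonincreasing along ingoing rays, and $m,\nu,\kappa\nu$ are nondecreasing along outgoing rays.

Throughout, $[\,\cdot\,]_{\beta;I}$ is the Hölder seminorm on $I$. The symbol $\Delta$ denotes the difference of the values at two points of one outgoing ray.

## 2. The regular region

The data (1.2) are not of bounded variation, so we first supply an existence theory. Fix $\beta\in(0,1/2)$. A *datum* is a locally $\beta$-Hölder, square integrable function $\vartheta$ on $[0,\infty)$ with $\vartheta(0)=0$. Its total mass $M_0$ is finite.

For $u_1\le v_1$ let $\mathcal D(u_1,v_1)=\{0\le u\le u_1,\ u\le v\le v_1\}$. Given continuous functions $\lambda>0$ and $\alpha$ on this set, with $\alpha(u,\cdot)$ uniformly $\beta$-Hölder, define as in [4], by integration from the center along outgoing rays,

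$$(2.1a)\qquad r=\int_u^v\lambda\,dv',\quad \phi=\frac1r\int\alpha\,dr,\quad\theta=\alpha-\phi,\quad g=\exp\int\theta^2\frac{dr}r,\quad\bar g=\frac1r\int g\,dr .$$

The pair $(\lambda,\alpha)$ is a *solution* if

$$(2.1b)\qquad \partial_u\log\lambda=-b,\qquad\partial_u\alpha=b\theta,\qquad b=\lambda(u,u)\,\frac{g-\bar g}r,$$

with $\lambda(0,v)=1$ and $\alpha(0,v)=\vartheta(v)+\int_0^v\vartheta\,dr/r$.

LEMMA 1. (i) *For each $v_1$ there is a solution on $\mathcal D(u_1,v_1)$ for some $u_1>0$. A solution on $\mathcal D(u_1,v_1)$ is unique and depends only on $\vartheta|_{[0,v_1]}$. It persists, and varies continuously, under small changes of the datum in $C^\beta[0,v_1]$.*

(ii) *Suppose that the solution exists on $\mathcal D(u,v_1)$ for all $u<u_1$. Suppose also that on the union of these sets $\inf\lambda>0$ and $|\theta|\le Cr^\delta$ for some $\delta>0$. Then it exists on $\mathcal D(u_1+\varepsilon,v_1+\varepsilon)$ for some $\varepsilon>0$.*

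(iii) *Off the center, a solution satisfies* (1.3) *with $\kappa=g/\bar g$ and $\nu=\lambda(u,u)\bar g$.*

*Proof.* Put $z=v-u$. On an outgoing ray we use the norm $\sup|\log\lambda|+\sup|\alpha|+[\alpha]_\beta$. If it is bounded, then $r\simeq z$, $|\theta|\lesssim z^\beta$ and $[\theta]_\beta\lesssim[\alpha]_\beta$. Since $\partial_vb=\lambda(u,u)\lambda r^{-2}(g\theta^2-2(g-\bar g))$,

$$(2.2)\qquad |b|\lesssim z^{2\beta-1},\qquad|\partial_vb|\lesssim z^{2\beta-2}.$$

With $z$ taken at the inner of the two points, it follows that

$$|\Delta b|\lesssim z^{\beta-1}|\Delta v|^\beta,\qquad|\Delta(b\theta)|\lesssim z^{2\beta-1}|\Delta v|^\beta .$$

For two pairs $(\lambda,\alpha)$, the differences of $b$ and $b\theta$ obey the same bounds multiplied by the norm of the difference of the pairs. The integral of $z^{2\beta-1}$ over a $u$-interval of length $T$ is $O(T^{2\beta})$. Hence the integrated form of (2.1b) is a contraction on a strip $u_0\le u\le u_0+T$, $v\le v_1$, where $T$ depends only on $v_1$ and the norm at $u_0$. This proves (i).

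In (ii) we may take $\delta\le1/2$. Now (2.2) holds with $\delta$ in place of $\beta$, so $\alpha$ is bounded and $|\Delta(b\theta)|\lesssim z^{2\delta-1}[\alpha]_\beta|\Delta v|^\beta$. Therefore

$$[\alpha(u)]_\beta\lesssim1+\int_0^u(u-u')^{2\delta-1}[\alpha(u')]_\beta\,du',$$

and by Gronwall's inequality the norm is bounded for $u<u_1$.

Fix $u_0<u_1$ and consider $[0,u_0]\times[v_1,v_1+\varepsilon]$. As long as the norm there is below any fixed bound, $b$ and $\phi$ differ from their values at $v_1$ by $O(\varepsilon^{1-\beta})$ in $C^\beta$. Regard (2.1b) as linear equations for $\log\lambda$ and $\alpha$, and note that $\int b(u,v_1)\,du=-\log\lambda(u_0,v_1)$ is bounded. For $\varepsilon$ small, depending on $u_0$, the solution thus exists on this rectangle with a bound independent of $u_0$. Choosing $u_0$ close to $u_1$ and applying the contraction once more proves (ii).

For (iii), we have $\partial_u\lambda=-b\lambda$ and $\partial_u(\lambda\alpha)=-b\lambda\phi$. Integration in $v$ gives

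$$\nu=\lambda(u,u)\bar g,\qquad\nu\zeta=-\int\nu\theta\,\frac{dr}r=O(z^\beta).$$

All of (1.3) follows directly, except the equation for $D_-m$. Differentiating

$$2m=\int_u^v\lambda\theta^2\exp\Big(-\int_{v'}^v\frac{\lambda\theta^2}r\Big)dv'$$

shows that $\partial_um$ exists and is $O(z^{2\beta})$. The other equations imply that $Z=\partial_um+\nu\zeta^2/(2\kappa)$ satisfies $D_+Z=-\theta^2Z$. Since $Z$ vanishes at the center, $Z=0$. ∎

The *regular region* $\mathcal U$ is the set of $(u,v)$ such that the solution exists on $\mathcal D(u,v)$. By Lemma 1 it is open in $\{0\le u\le v\}$. Set

$$v_*=\sup\{v:(v,v)\in\mathcal U\},\qquad U(v)=\sup\{u:(u,v)\in\mathcal U\}\le v_* .$$

If $v_*<\infty$, the point $O=(v_*,v_*)$ is the *first singularity*. On compact parts of $\mathcal U$ we have $\mu\lesssim r^{2\beta}$. By [7], a classical solution extends past any central point at which $\mu\to0$. So for smooth data, $O$ is also the first central singularity of the classical solution.

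The first inequality of the next lemma is a variant of Lemma 1 of [9].

LEMMA 2. *Let $p'$ lie to the future of $p$ on an ingoing ray, and let $T=\log(r(p)/r(p'))$. Then*

$$(2.3a)\qquad(\kappa\lambda)(p')\le(1+1/T)\,\lambda(p),$$

$$(2.3b)\qquad|(\lambda\theta)(p')-(\lambda\theta)(p)|^2\le T\,(1+\log\kappa(p))\,\lambda(p)^2 .$$

*Proof.* We integrate in $t=-\log r$. Since $\kappa\lambda$ is nonincreasing and equals $\lambda-D_-\lambda$,

$$T(\kappa\lambda)(p')\le\int\kappa\lambda\,dt\le(T+1)\lambda(p).$$

By (1.3a) and (1.4a), $D_-(\lambda(1+\log\kappa))\le-\lambda\zeta^2$. Hence $\int\lambda\zeta^2dt\le\lambda(p)(1+\log\kappa(p))$, and (2.3b) follows from (1.4b) and the Schwarz inequality. ∎

Together these give

$$(\lambda\theta^2)(p)\le2(1+1/T)(\lambda\theta^2/\kappa)(p')+2T(1+\log\kappa(p))\lambda(p).$$

Consider a rectangle $[u_0,u_1]\times[v_1,v_2]\subset\mathcal U$ on whose ingoing rays $T_-\le T\le T_+$. We integrate in $v$ and use (1.3b) and $2m\le r$ on $u=u_1$. This yields

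$$(2.4)\qquad\int_{u=u_0}\theta^2dr\le2(1+1/T_-)\,r(u_1,v_2)+2T_+\int_{u=u_0}(1+\log\kappa)\,dr .$$

LEMMA 3. *There is a universal constant $K$ such that $\kappa(p)\le K$ whenever the ingoing ray from $p$ remains in $\mathcal U$ until its radius is $r(p)/2$.*

*Proof.* Let $p=(u_0,v_2)$ and rescale so that $r(p)=1$. Define $v_1,u_1$ by $r(u_0,v_1)=4/5$ and $r(u_1,v_1)=16/25$. The resulting rectangle lies in $\mathcal U$. Since $\nu$ is nondecreasing in $v$, each of its ingoing rays loses at least $4/25$ in radius. We may thus take $T_-=4/25$ and $T_+=1/2$.

Let $Y=\int_{4/5}^1\theta^2dr/r$ on $u=u_0$. From $\kappa=g/\bar g$ we get $\kappa\le e^Y/(r-4/5)$ on this segment. Then (2.4) gives

$$Y\le\tfrac54\big(\tfrac{29}2+\tfrac15(Y+2+\log5)\big).$$

Hence $Y<26$ and $\kappa(p)\le5e^{26}$. ∎

The following is a form of the trapped sphere criterion of [6].

LEMMA 4. *Let $[u_0,u_1]\times[v_1,v_2]\subset\mathcal U$, $R=r(u_0,v_1)$ and $0<s\le1/4$. Suppose that $r(u_0,v_2)\le(1+s)R$ and $r(u_1,v_1)\le sR$. Then on $\{u_0\}\times[v_1,v_2]$ we have $\kappa\le K$ and $\int\theta^2dr/r\le Cs^{2/3}$, with $C$ universal.*

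*Proof.* Decrease $u_1$ so that $r(u_1,v_1)=sR$. Since $\lambda$ is nonincreasing in $u$, $r(u_1,v_2)\le2sR\le R/2$. Lemma 3 gives $\kappa\le K$. Then (2.4), with $T_-=\log2$ and $T_+=\log(2/s)$, bounds the integral by $Cs\log(2/s)$. ∎

An outgoing ray *escapes* if it lies in $\mathcal U$ for all $v$ and $r\to\infty$ along it. Its spheres are then *visible*. Let $u_H$ be the supremum of the escaping $u$. The *final mass* is $M_f=\lim_{u\uparrow u_H}\lim_{v\to\infty}m$.

Following [10], future null infinity is *complete* if the affine length of the ingoing ray $v$ in the region $0\le u<u_H$ tends to infinity with $v$. The affine parameter is normalized so that $r$ decreases at unit rate on $C_0^+$. This length equals $\int\kappa\lambda\,|dr|/\kappa(0,v)$, and $\kappa(0,v)\to1$. The completeness argument below is that of [5], [12].

LEMMA 5. (i) *For $v\le v_*$ we have $U(v)=v$, and $\kappa\le K$ on the ray $v$.*

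(ii) *Suppose that $v>v_*$ and $U(v)<v_*$. Then along the ray $v$, as $u\to U(v)$, $\mu\to1$ and $r$ tends to a limit $\rho>0$. Moreover $u_H\le U(v)$, $M_f\ge\rho/2$, and future null infinity is complete.*

*Proof.* For $v<v_*$, (i) follows from Lemma 3. Let $v\ge v_*$ and $U=U(v)<v_*$, and choose $v'\in(U,v_*)$. On $[0,U)\times[v',v]$ the radius is bounded below, and $\lambda\theta$ is bounded by (2.3b). Lemma 1(ii) forces $\inf\lambda=0$ there. So $\kappa$ is unbounded, by (1.3a). For $v=v_*$ this contradicts the bound $\kappa\le K$, which extends by continuity. This proves (i).

For $v>v_*$, the function $\nu$ is bounded above and below on the same rectangle, because $0\le\partial_v\log(r\nu)=\kappa\lambda/r\le\kappa(0,\cdot)/r$. Since $\kappa\nu$ is nondecreasing in $v$, $\kappa$ is unbounded on the ray $v$ itself. As $m$ and $r$ are monotone along it, $\mu\to1$. The bounds for $u_H$ and $M_f$ follow from the definitions and the monotonicity of $m$.

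Fix $R_0>4M_0$. Where $r\ge R_0$ we have $\kappa-1\le R_0/r$, hence $\lambda\ge1/e$. No ingoing ray can end there in the manner just described. So an outgoing ray escapes if and only if it reaches a radius greater than $R_0$. This is an open condition, and therefore $r\le R_0$ on $u=u_H$. Thus every ingoing ray of large $v$ descends to radius $R_0$ by the time $u_H$. Its affine length is at least $(v-R_0)/(e\kappa(0,v))$. ∎

In case (ii) we say that the ray ends on the *apparent horizon*. There is then a black hole $u\ge u_H$ with $O$ in its interior.

We call the development *regular* if $v_*=\infty$ and $\lambda$ is bounded below for large $v$. Then all outgoing rays escape, and both the center and future null infinity are complete.

## 3. The regularity theorem

Fix $\sigma\in(0,1/4]$ and put $q=\sigma/4$. In this section constants depend only on $\sigma$, unless otherwise stated. Let $p=(u_1,v_1)$ be a point with $v_1\le v_*$ and $r(p)=R>0$. Denote by $S(p)$ the segment $(1-\sigma)R\le r\le R$ of the outgoing ray through $p$. Denote by $\tilde p$ the point of radius $qR$ on the ingoing ray from $p$.

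Smallness of $\mu(p)$ does not exclude strong gravity very near the center. The next lemma shows that mass cannot remain there. It is a local and quantitative relative of the result of [5].

LEMMA 6. *If $\varepsilon=\mu(p)$ is sufficiently small and $\omega$ is the oscillation of $\alpha$ on $S(p)$, then*

$$\mu(\tilde p)\le\varepsilon/16+C\omega^2 .$$

*Proof.* Since $\mu(\tilde p)\le\varepsilon/q$, we may assume that $\varepsilon>0$ and $\omega\le\sqrt\varepsilon$. Rescale so that $R=1$. Reparametrize $u$ and $v$ so that $\lambda=1$ on $u=u_1$ and $\nu=1$ on $v=v_1$; the equations (1.3) are unchanged. In the region $u\ge u_1$, $v\le v_1$ we have $2m\le\varepsilon$ and $\kappa-1\le K\varepsilon/r$. Hence

$$(3.1)\qquad e^{-K\varepsilon/r}\le\lambda,\nu\le1,\qquad\int\theta^2dr\le K\varepsilon,\qquad\int\zeta^2|dr|\le K\varepsilon,$$

the integrals being taken along outgoing and ingoing rays respectively.

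Add a constant to $\phi$ so that $\alpha(p)=0$. By (3.1), $|\phi|\lesssim\sqrt\varepsilon$ on $S(p)$. Integrating along $v=v_1$ and then inward along outgoing rays gives $|\phi|\lesssim(\varepsilon/r)^{1/2}$ in the whole region.

Let $J$ be the interval of $u$ on which $q\le r(u,v_1)\le2q$. For $u\in J$ and $r(u,v)\ge\varepsilon$,

$$(3.2)\qquad v_1-v\le\int_\varepsilon^{\sigma/2}e^{K\varepsilon/r}dr\le\sigma .$$

So the ingoing ray through such a point comes from $S(p)$. At these points (1.4c) gives

$$|\alpha|\lesssim\omega+(\varepsilon/r)^{3/2},\qquad|\xi|\lesssim|\xi(u,v_1)|+(\varepsilon/r)^{3/2}.$$

Also $\int_J\xi^2(u,v_1)\,du\lesssim\varepsilon$ by (3.1). The function $\psi=r\phi$ satisfies $\partial\psi/\partial r=\alpha$ on outgoing rays and is $O(\varepsilon)$ at $r=\varepsilon$. Therefore

$$(3.3)\qquad|\psi|\lesssim\varepsilon+\omega r,\qquad|\theta|\lesssim\omega+\varepsilon/r\qquad(u\in J,\ r\ge\varepsilon).$$

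Put $\rho=\varepsilon^{2/3}$ and let $\Sigma$ be the curve $r=\rho$, $u\in J$. On level curves of $r$ we use the measure $dl=\nu\,du=\lambda\,dv$, so that $d/dl=(D_-+D_+)/r$. The bounds above give

$$\int_\Sigma(\alpha^2+\xi^2)\,dl\lesssim\varepsilon,\qquad\sup_\Sigma|\psi|\lesssim\varepsilon .$$

To improve the second bound we use the regularity of the center. Let $Q=\int_0^rr'\theta\,dr'$ along outgoing rays. By (1.4b), $\partial_u(r\lambda\theta)=\partial_v(r\nu\zeta)$. Hence $D_+Q=r^2\theta$ and $D_-Q=r^2\zeta$. By (3.1) and (3.3), $|Q|\lesssim\varepsilon\rho$ on $\Sigma$. Along $\Sigma$,

$$\frac{dQ}{dl}=\rho(\alpha+\xi)-2\psi,\qquad\frac{d\psi}{dl}=\alpha-\xi .$$

Integrating $d(Q\psi)/dl$, we obtain

$$\int_\Sigma\psi^2dl\lesssim\varepsilon^2\rho+\varepsilon^{3/2}\rho\lesssim\varepsilon^{13/6}.$$

Since $\theta=\alpha-\psi/\rho$ and $\zeta=\xi-\psi/\rho$ on $\Sigma$, it follows that

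$$(3.4)\qquad\rho^2\int_\Sigma(\theta^2+\zeta^2)\,dl\lesssim\varepsilon^{13/6}.$$

We now propagate this bound toward the center. Let $(u_a,v_a)$ and $(u_b,v_b)$ be the past and future ends of $\Sigma$, and let $\mathcal W=\{u\le u_b,\ v\ge v_a,\ r\le\rho\}$. Both rays through a point of $\mathcal W$ reach $\Sigma$ within $\mathcal W$. Let $\Phi(r)$ be the integral of $(\theta^2+\zeta^2)\,dl$ over the level curve of radius $r$ in $\mathcal W$. We have

$$D_-(\lambda\theta^2)=\lambda\big((\kappa-1)\theta^2+2\theta\zeta\big),\qquad-D_+(\nu\zeta^2)=\nu\big((\kappa-1)\zeta^2+2\theta\zeta\big).$$

Integration along the rays gives

$$\Phi(r)\le\Phi(\rho)+\int_r^\rho\Big(2+\frac{K\varepsilon}{r'}\Big)\Phi(r')\frac{dr'}{r'} .$$

Hence $r^2\Phi(r)\le e^{K\varepsilon/r}\rho^2\Phi(\rho)$.

Put $\eta=q/32$, and let $u$ lie in the later half $J'$ of $J$. By (3.1), the outgoing ray $u$ meets $\Sigma$ at some $v\ge v_a+q/4$. Its part $\eta\varepsilon\le r\le\rho$ has $v$-length $O(\rho)$, and so lies in $\mathcal W$ when $\varepsilon$ is small. By (3.4),

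$$\int_{J'}\int_{\eta\varepsilon}^\rho\theta^2dr\,du\lesssim\int_{\eta\varepsilon}^\rho\Phi(r)\,dr\lesssim\varepsilon^{7/6}.$$

Choose $u\in J'$ for which the inner integral is $O(\varepsilon^{7/6})$. On this ray we use $2m\le r$ at $r=\eta\varepsilon$, and (3.3) for $r\ge\rho$. We find

$$2m(\tilde p)\le2m(u,v_1)\le\eta\varepsilon+C\varepsilon^{7/6}+C(\omega^2+\varepsilon^2/\rho).$$

Division by $q$ proves the lemma. ∎

THEOREM 3.1. *There are $\varepsilon_1>0$, depending only on $\sigma$, and $\varepsilon_2>0$, $\delta\in(0,\beta)$, $C_\beta$, depending also on $\beta$, with the following property. Suppose that $\mu(p)\le\varepsilon_1^2$ and that on $S(p)$*

$$(3.5)\qquad|\Delta\alpha|\le\omega_1d^{1/2}+\omega_2d^\beta,\qquad d=|\Delta r|/R,$$

*with $\omega_1\le\varepsilon_1$ and $\omega_2\le\varepsilon_2$. Then on the ingoing ray from $p$,*

$$(3.6)\qquad\mu+\theta^2\le C_\beta\,(\mu(p)+\omega_1^2+\omega_2^2)\,(r/R)^{2\delta}.$$

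It is essential for what follows that $\varepsilon_1$ does not depend on $\beta$.

*Proof.* Normalize as in Lemma 6, and put $y=\mu(p)^{1/2}$ and $E=y+\omega_1+\omega_2$. By (3.2), the ingoing rays through $S(\tilde p)$ come from $S(p)$. Between the two segments they have $r\ge q/2$.

On $S(p)$ the oscillations of $\alpha$ and $\phi$, and the root mean square of $\theta$, are $O(E)$. So $|\theta|\lesssim E$ there. By (1.4b) and (3.1), the same holds between the segments. In that region $b\lesssim y^2$, $|\partial_vb|\lesssim E^2$ and $|\partial_v\phi|\lesssim E$. Thus (1.4d) gives

$$|\partial_u\Delta\alpha|\le Cy^2|\Delta\alpha|+CE^3|\Delta v| .$$

By (3.1), the relative separations of two rays on the two segments satisfy $d\le qe^{Cy^2}\tilde d$. Since $q^{1/2}\le1/4$, for small $y$ the inequality (3.5) holds at $\tilde p$ with the constants

$$\tilde\omega_1=\tfrac13\omega_1+C_1E^3,\qquad\tilde\omega_2=e^{C_1y^2}q^\beta\omega_2 .$$

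By Lemma 6 we also have $\tilde y\le y/4+C_1(\omega_1+\omega_2)$.

Put $Z=\omega_1+y/(12C_1)$ and $Y=\omega_2$. There is $z_0>0$ such that $Z,Y\le z_0$ implies

$$\tilde Z\le Z/2+Y,\qquad\tilde Y\le e^{C_2Z^2}q^\beta Y .$$

We iterate, starting from $Z_0\le z_0/2$ and $Y_0\le z_0/8$. If $Y_i\le2Y_0$ for $i\le j$, then $Z_i\le2^{-i}Z_0+4Y_0\le z_0$ for $i\le j+1$. Consequently

$$\sum_{i\le j}C_2Z_i^2\le C_3Z_0^2+C_3Y_0^2(j+1).$$

Choose $\varepsilon_1$ so that $C_3Z_0^2\le\log2$, and $\varepsilon_2$ so that $C_3Y_0^2\le\frac\beta2\log(1/q)$. By induction, $Y_j\le2Y_0q^{\beta j/2}$ for all $j$. Hence $Z_j+Y_j\le C_\beta(Z_0+Y_0)q^{\delta j}$, provided that $1>q^\delta>\max(1/2,q^{\beta/2})$. Between consecutive steps $\mu+\theta^2\lesssim(Z_j+Y_j)^2$, which gives (3.6). ∎

We call a point *quiet* if it satisfies the hypotheses of Theorem 3.1. An ingoing ray $v_0\le v_*$ is *quiet at radius $R$* if its point $(u_1,v_0)$ of radius $R$ is quiet, together with all points $(u_1,v)$ with $v<v_0$ close to $v_0$.

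LEMMA 7. *The ray $v_*$ is not quiet at any radius.*

*Proof.* Otherwise (3.6) holds uniformly for $u\ge u_1$ and $v_*-\varepsilon<v\le v_*$. There $\int(\kappa-1)|dr|/r$ is bounded along ingoing rays, so $\lambda$ is bounded below. The rest of the past of $O$ lies in two compact subsets of $\mathcal U$, namely $\mathcal D(u_1,v_*)$ and $\mathcal D(v_*-\varepsilon,v_*-\varepsilon)$. Lemma 1(ii) then extends the solution beyond $O$, a contradiction. ∎

## 4. The instability theorem

Fix an ingoing ray $v_0$ with $0<v_0\le v_*$, and denote restriction to it by a subscript $0$. We parametrize it by $t\ge0$, where $r_0=v_0e^{-t}$. Then $\lambda_0=e^{-\gamma}$, where $\gamma(t)=\int_0^t(\kappa_0-1)\,dt'$ is the blue-shift function of [9].

Let $H_0\in(0,1/4]$ and $\sigma_0\in(0,1/16]$ be universal constants, to be chosen below. Define

$$(4.1)\qquad\Lambda(t)=\max_{0\le t'\le t}\lambda_0(t')e^{-H_0(t-t')},\qquad x(t)=\frac{\sigma_0r_0(t)}{\Lambda(t)} .$$

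The function $\Lambda$ is Lipschitz, with $\Lambda(0)=1$ and $-H_0\le\Lambda'/\Lambda\le0$. Hence

$$(4.2)\qquad-1\le x'/x\le-3/4 .$$

We call $t>0$ a *contact time* if $\Lambda(t)=\lambda_0(t)$. At a contact time $\mu_0\le\kappa_0-1\le H_0$. At all other times $\Lambda'/\Lambda=-H_0$. Contact times are the analogue of the hyperbolic times of smooth dynamics [1].

Let $L(v_0,x)$ be the mean of $\vartheta$ over $[v_0+3x/4,v_0+x]$ minus its mean over $[v_0,v_0+x/2]$.

THEOREM 4.1. *There are universal constants $H_0,\sigma_0,C_0$, and a constant $\omega_0>0$ depending on $\beta$, such that the following hold with $\sigma=\sigma_0/4$ and $x=x(t)$.*

(i) *If $t$ is a contact time and $x^\beta[\vartheta]_{\beta;[v_0-x,v_0]}\le\omega_0\Lambda(t)$, then the ray $v_0$ is quiet at radius $r_0(t)$.*

(ii) *If there is $u_1$ with $(u_1,v_0+x)\in\mathcal U$ and $r(u_1,v_0)\le\sigma_0r_0(t)$, then $|L(v_0,x)|\le C_0\Lambda(t)$.*

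Part (ii) is a version, at a single scale, of the instability mechanism of [9] and [17]. Part (i) will supply the blue-shift which it needs.

*Proof.* The constants below are independent of $\beta$ and $H_0$. Let $I=[v_0-x,v_0]$ in case (i) and $I=[v_0,v_0+x]$ in case (ii). Consider two ingoing rays issuing from $I$. Put $d=|\Delta v|/x$ in case (i) and $d=1$ in case (ii).

We claim that on the outgoing ray corresponding to $t$,

$$(4.3)\qquad\tfrac12\lambda_0\le\lambda\le2\lambda_0,\qquad|\Delta\log\lambda|\lesssim d^{2/3},\qquad|\Delta(\lambda\theta)-\Delta\vartheta|\lesssim\Lambda(t)\,d^{2/3}.$$

By (4.1), for $t'\le t$,

$$(4.4)\qquad\lambda_0(t')\le\Lambda(t)e^{(t-t')/4},\qquad\lambda_0(t')\,x\le\sigma_0r_0(t')e^{-3(t-t')/4}.$$

Suppose that the first bound in (4.3) holds on $I$ up to the time $t'$. Then the radii on $I$ lie between $r_0/2$ and $2r_0$. The relative separation of the two rays is at most

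$$s=4\sigma_0\,d\,e^{-3(t-t')/4}\le1/4 .$$

Lemma 4 applies with this $s$. In case (i) we apply it to the interval between the two rays, both of which descend to the center by Lemma 5(i). In case (ii) we apply it to all of $I$, using the hypothesis and the inequality $sr_0(t')\ge\sigma_0r_0(t)$. Thus between the rays

$$\kappa\le K,\qquad\nu\simeq\nu_0,\qquad\int\theta^2\frac{dr}r\lesssim s^{2/3}.$$

By (1.4d), $|\Delta b|\lesssim(\nu_0/r_0)s^{2/3}$. Since $du=(r_0/\nu_0)\,dt'$ and $\lambda=1$ initially,

$$(4.5)\qquad|\Delta\log\lambda|(t')\lesssim(\sigma_0d)^{2/3}e^{-(t-t')/2}.$$

We fix $\sigma_0$ so small that this gives $|\Delta\log\lambda|\le1/2$. By continuity, the first two bounds in (4.3) hold up to the time $t$.

Next, (1.4b) and the Schwarz inequality give $|\Delta(\nu\zeta)|\lesssim\nu_0s^{2/3}$. In particular $|\nu\zeta|\lesssim\nu_0(1+|\zeta_0|)$ on $I$. Since $\partial_u(\lambda\theta)=\lambda\nu\zeta/r$, we obtain from (4.4) and (4.5)

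$$|\Delta(\lambda\theta)(t)-\Delta\vartheta|\lesssim\Lambda(t)\,d^{2/3}\int_0^te^{-(t-t')/4}(1+|\zeta_0|)\,dt' .$$

By (1.4a), the integral of $\zeta_0^2$ over any unit interval is at most $K+\log K$. The last integral is therefore bounded, and (4.3) is proved.

In case (ii), at the time $t$,

$$\int_I(\lambda\theta)^2dv\le2\lambda_0\int\theta^2dr\lesssim\lambda_0r_0\lesssim\Lambda^2x .$$

By (4.3), $\vartheta-\lambda\theta$ is constant on $I$ up to an error $O(\Lambda)$. Hence $|L(v_0,x)|\lesssim\Lambda$.

In case (i) we have $\Lambda=\lambda_0$. Put $\omega=x^\beta[\vartheta]_{\beta;I}/\Lambda$, and suppose that $\omega\le1$. Since $\mu_0\le H_0$, the mean of $\theta^2$ over $I$ is $O(H_0)$. By (4.3), $\lambda\theta$ has oscillation $O(\lambda_0)$. So $|\theta|\lesssim1$ on $I$, and then

$$(4.6)\qquad|\Delta\theta|\le2\omega d^\beta+Cd^{2/3}.$$

Every subinterval of $I$ of length $H_0^{1/2}x$ contains a point where $|\theta|\lesssim H_0^{1/4}$. By (4.6), $|\theta|\lesssim H_0^{1/4}+\omega$ on all of $I$. We interpolate this bound with (4.6), and use $|\Delta\phi|\lesssim d\sup|\theta|$, to get

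$$|\Delta\alpha|\le2\omega d^\beta+C(H_0^{1/4}+\omega)^{1/4}d^{1/2}.$$

Finally, $|\Delta r|/r_0\ge\sigma_0d/2$. In particular $I$ has relative width at least $2\sigma$. So for the points $p$ of this outgoing ray near its outer end, $S(p)$ lies over $I$ and $\mu(p)\le2H_0$. At these points (3.5) holds with

$$\omega_1=C(H_0^{1/4}+\omega)^{1/4},\qquad\omega_2=C\omega .$$

We choose $H_0$ so that $2H_0\le\varepsilon_1^2$ and $C(2H_0^{1/4})^{1/4}\le\varepsilon_1$. This choice is universal. We then take $\omega_0=\min(H_0^{1/4},\varepsilon_2/C)$. ∎

## 5. The exceptional set

The *exceptional set* $\mathcal E$ consists of the data for which neither of the following holds:

(R) the development is regular;

(B) $v_*<\infty$, and $U(v)<v_*$ for every $v>v_*$.

In both cases future null infinity is complete. In case (B) every ingoing ray outside the past light cone of $O$ ends on the apparent horizon. Since $\mathcal U$ is open, $U(v)\to v_*$ as $v\downarrow v_*$. Thus the apparent horizon issues from $O$, and the singularity is not even locally naked.

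Fix $H\in(0,H_0)$ and put $\beta=H/2$. We realize fractional Brownian motion as in [18]:

$$B(y)=c_H\int_{-\infty}^\infty\big((y-z)_+^{H-1/2}-(-z)_+^{H-1/2}\big)\,dW(z).$$

Here $W$ is a two-sided Brownian motion, with augmented filtration $\mathcal F_v$. Let $\chi$ be a smooth probability density supported in $(0,1)$. For $0\le h\le1$ set

$$B_h(r)=\int B\big((r-hy)_+\big)\chi(y)\,dy .$$

Then $B_0=B$ on $[0,\infty)$, and $B_h$ is smooth for $h>0$.

Let $H'\in(H,1]$. Let $f$ be a function on $[0,\infty)$ with $f(0)=0$ which is $H'$-Hölder on $[0,1]$. We require that the functions $r\mapsto Rf(Rr)$, $R\ge1$, be bounded in $C^{H'}[1/2,1]$. For $a>0$ we consider the random datum

$$(5.1)\qquad\vartheta=f+wB_h,\qquad w(r)=a(1+r)^{-2}.$$

THEOREM 5.1. *There are $c,\delta>0$, depending only on $H$, and $C$, depending on $H,f,a$, with the following property. Let $0<\ell\le1$ and $0\le h\le\ell$. Then, with probability at least $1-C\ell^c$:*

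(i) *Future null infinity is complete. The development either is regular, or contains a black hole of final mass at least $\ell/2$ with $O$ in its interior.*

(ii) *Every visible sphere of radius $r<\ell$ satisfies $2m/r\le r^\delta$.*

THEOREM 5.2. *For $h=0$, the exceptional set $\mathcal E$ has probability zero.*

We first show that $B$ has its typical size at most scales, around every point. For $y\in\mathbb R$ put

$$N_j(y)=2^{j(H-\beta)}[B]_{\beta;[y-2^{-j},\,y+2^{-j}]}.$$

LEMMA 8. *There is $M=M(H)$ such that, for all $y$ and $n$,*

$$\mathbb P\Big(\sum_{j=1}^nN_j(y)^2>Mn\Big)\le e^{-2n}.$$

*Proof.* The quantity $F=(\sum_{j\le n}N_j^2)^{1/2}$ is a seminorm of $B$. By scaling and stationarity of the increments, $\mathbb EF\le C\sqrt n$. The Gaussian concentration inequality [14] states that

$$\mathbb P(F>\mathbb EF+s)\le e^{-s^2/(2F_*^2)},$$

where $F_*$ is the supremum of $F$ on the unit ball of the Cameron–Martin space. It suffices to bound $F_*$ independently of $n$ and $y$.

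The Cameron–Martin norm is a multiple of the $\dot H^{H+1/2}$ norm,

$$\|G\|^2=\iint\frac{|G(z)-G(z')|^2}{|z-z'|^{2+2H}}\,dz\,dz' .$$

Let $I_i^\pm=y\pm[2^{-i-1},2^{-i}]$. Let $e_i^2$ be the part of this integral over $(I_i^+)^2\cup(I_i^-)^2$, so that $\sum e_i^2\le\|G\|^2$. The scale invariant Sobolev embedding on an interval gives $[G]_{H;I_i^\pm}\lesssim e_i$. Hence, for $G$ in place of $B$,

$$N_j\lesssim\sum_{i\ge j}2^{-(i-j)(H-\beta)}e_i .$$

Young's inequality gives $F(G)\lesssim\|G\|$. ∎

We now begin the proof of the theorems. Let $\delta$ be the exponent of Theorem 3.1. For an integer $n$ define $\tau=\tau_n$ by

$$(5.2)\qquad\tau=v_*\wedge\inf\{v<v_*:\text{the ray }v\text{ has a point with }0<r<e^{-n},\ \mu>r^\delta\}.$$

By Lemma 1(i), $\{\tau<v\}\in\mathcal F_v$. So $\tau$ is a stopping time.

On compact parts of $\mathcal U$ we have $\mu\lesssim r^{2\beta}$, and $\delta<2\beta$. Hence $\tau>0$, and a finite $\tau$ satisfies the following alternative:

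$$(5.3)\qquad\tau=v_*,\quad\text{or the ray }\tau\text{ has a point with }0<r\le e^{-n},\ \mu\ge r^\delta .$$

Let $u_n$ be the least $u$ with $r(u,\tau)\le e^{-n}$, and consider the event

$$\mathcal B_n=\{\tau<\infty,\ (u_n,\tau+1/n)\in\mathcal U\}.$$

We shall prove that

$$(5.4)\qquad\mathbb P(\mathcal B_n)\le Ce^{-cn}\qquad\text{whenever }h\le e^{-n}.$$

In doing so we may assume $n$ large, depending on $H,f,a$.

*The position of the stopped ray.* Let $X=\sup_{R\ge1}R^{\beta-1}[B]_{\beta;[0,R]}$. This is finite almost surely, by scaling and summation over dyadic $R$. By Gaussian concentration, $\mathbb P(X>n)\le Ce^{-n}$. Uniformly in $h$,

$$\sup_{[v/2,v]}|\vartheta|+v^\beta[\vartheta]_{\beta;[v/2,v]}\lesssim(1+X)\min(v^\beta,v^{-1}).$$

Thus at $p=(0,v)$ the inequality (3.5) holds with $\omega_1=0$ and

$$(5.5)\qquad\mu(p)+\omega_2^2\lesssim(1+X)^2\min(v^{2\beta},v^{-1}).$$

There is therefore $k_0=k_0(H)$ such that, if $X\le n$, every ray $v\le v_*$ outside $[n^{-k_0},n^{k_0}]$ is quiet at its initial radius. On such a ray, (3.6) and (5.5) give $\mu\le Cn^2r^{2\delta}$, which is less than $r^\delta$ for $r\le e^{-n}$. In view of (5.3) and Lemma 7, a finite $\tau$ must satisfy

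$$(5.6)\qquad n^{-k_0}\le\tau\le n^{k_0}.$$

Let $\mathcal G_n$ be the event that $X\le n$ and that $\sum_{j\le n}N_j(y)^2\le Mn$ for all $y\in2^{-n}\mathbb Z\cap[0,n^{k_0}]$. By Lemma 8, its complement has probability at most $Ce^{-n}$.

*The amplified noise is large at many scales.* Suppose that $\mathcal G_n$ occurs and $\tau<\infty$. We apply Section 4 to the ray $v_0=\tau$, and define

$$A(t)=\frac{w(\tau)\,x(t)^H}{\Lambda(t)},\qquad N(t)=\frac{x(t)^{\beta-H}}{w(\tau)}\,[\vartheta]_{\beta;[\tau-x(t),\tau]}.$$

The ray $\tau$ is not quiet at any radius $R\ge e^{-n/3}$. For otherwise (3.6) would give $\mu\le Cr^{4\delta/3}<r^\delta$ for $r\le e^{-n}$, contradicting (5.3) and Lemma 7. By (5.6), $r_0(t)\ge e^{-n/3}$ for $t\le n/4$. Theorem 4.1(i) now shows that

$$(5.7)\qquad A(t)N(t)>\omega_0\qquad\text{at every contact time }t\le n/4 .$$

For $\sqrt n\le t\le n/4+1$, (4.2) and (5.6) give

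$$(5.8)\qquad e^{-n/3}\le\sigma_0r_0(t)\le x(t)\le n^{k_0}e^{-3\sqrt n/4}.$$

In particular $16h\le x\le1/n$. The contributions to $N$ of $f$ and of the variation of $w$ are at most $n^Cx^{H'-H}$, and hence at most $1$ each. So

$$N\le2+2x^{\beta-H}[B]_{\beta;[\tau-2x,\tau]}\le2+4N_j(y).$$

Here $y$ is a point of the grid within $2^{-n}$ of $\tau$, and $j=j(t)\le n$ is determined by $2^{-j-1}<3x\le2^{-j}$. By (4.2), each $j$ occurs on a $t$-interval of length at most $1$. Therefore

$$\int_{\sqrt n}^{n/4}N^2dt\le(2+32M)\,n .$$

Given $M_1>0$, let $\mathcal Z$ be the set of $t\in[0,n/4]$ with $t\le\sqrt n$ or $N(t)>M_1$. Then

$$|\mathcal Z|\le\sqrt n+(2+32M)\,n/M_1^2 .$$

Put $A_0=\omega_0/M_1$ and $\mathcal S=\{t\in[0,n/4]:A(t)<A_0\}$. By (5.7), $\mathcal S\setminus\mathcal Z$ contains no contact time. Now

$$(\log A)'=-H-(1+H)\Lambda'/\Lambda .$$

This is at least $-H$ almost everywhere, and at least $H_0-H$ away from contact times. The nonnegative function $(\log(A_0/A))_+$ thus decreases at a rate at least $H_0-H$ on $\mathcal S\setminus\mathcal Z$. It increases at a rate at most $H$ on $\mathcal Z$, and it vanishes off $\mathcal S$. Its initial value is $O(\log n)$, by (5.6). Hence

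$$|\mathcal S\cup\mathcal Z|\le\frac{C\log n+H_0|\mathcal Z|}{H_0-H}\le\frac n8,$$

if $M_1$ is fixed large enough, depending only on $H$.

Consequently $A\ge A_0$ on a subset of $[\sqrt n,n/4]$ of measure at least $n/8$. Rounding these times up to integers, we conclude that the set

$$\mathcal K=\{k\in\mathbb Z:\ \sqrt n\le k\le n/4+1,\ A(k)\ge A_0/2\}$$

has at least $n/8$ elements.

*The noise beyond the stopped ray.* For fixed $t$, the value of $\lambda_0(t)$ on the ray $v$, multiplied by the indicator of $\{v\le v_*\}$, is an adapted and left-continuous process in $v$. So the set $\mathcal K$ and the numbers $x_k=x(k)$ are $\mathcal F_\tau$-measurable. By (4.2), $x_{k+1}\le x_k/2$.

Suppose that $\mathcal B_n$ occurs as well. By (5.8), Theorem 4.1(ii) applies at each $k\in\mathcal K$ with $u_1=u_n$. It gives

$$(5.9)\qquad|L(\tau,x_k)|\le\frac{2C_0}{A_0}\,w(\tau)\,x_k^H\qquad\text{for all }k\in\mathcal K .$$

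We bound the conditional probability of (5.9) given $\mathcal F_\tau$, on the $\mathcal F_\tau$-measurable event that (5.6) holds and $|\mathcal K|\ge n/8$. The process $\tilde W(z)=W(\tau+z)-W(\tau)$ is a Brownian motion independent of $\mathcal F_\tau$. For $y\ge0$, $B(\tau+y)$ is the sum of an $\mathcal F_\tau$-measurable function of $y$ and

$$c_H\int_0^y(y-z)^{H-1/2}d\tilde W(z).$$

To see this, note that $\int_0^yB$ equals $c_H\int_0^y(y-z)^{H-1/2}W(z)\,dz$ plus an $\mathcal F_0$-measurable function, simultaneously for all $y\ge0$. It remains to split $W$ at $\tau$.

Given $\mathcal F_\tau$, we therefore have

$$L(\tau,x_k)=c_k+\int_0^{x_k}\Gamma_k(z)\,d\tilde W(z),$$

with $c_k$ and $\Gamma_k$ deterministic. For $x_k/2\le z\le5x_k/8$, only the first of the two means defining $L$ contributes to $\Gamma_k(z)$. Since $h\le x_k/16$, we find $\Gamma_k(z)\gtrsim w(\tau)x_k^{H-1/2}$ there.

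Condition also on $\tilde W|_{[0,x_k/2]}$. This determines $L(\tau,x_{k'})$ for every $k'>k$. The variable $L(\tau,x_k)$ remains Gaussian, with standard deviation at least $c'w(\tau)x_k^H$, where $c'=c'(H)>0$. This is the local nondeterminism of fractional Brownian motion [20], used at a stopping time.

Whatever the conditional mean, the $k$-th inequality in (5.9) thus has conditional probability at most $1-p_0$, with $p_0=p_0(H)>0$. Conditioning successively, we obtain

$$\mathbb P(\mathcal B_n\cap\mathcal G_n)\le(1-p_0)^{n/8}.$$

This proves (5.4), with $c$ depending only on $H$.

*Proof of Theorem* 5.1. Choose $n$ with $e^{-n-1}<\ell\le e^{-n}$; we may assume $n\ge1$. Suppose that $X<\infty$ and that $\mathcal B_n$ does not occur.

If $\tau=\infty$, then $v_*=\infty$ and (ii) holds by (5.2). By (5.5), all rays of large $v$ are quiet at their initial radius. By (3.6) and (1.3a), $\lambda$ is bounded below on them. So the development is regular.

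If $\tau<\infty$, then

$$(5.10)\qquad0<U(\tau+1/n)\le u_n<\tau\le v_* .$$

By Lemma 5(i), $\tau+1/n>v_*$. By Lemma 5(ii), the ray $\tau+1/n$ ends on the apparent horizon, at a radius at least $r(u_n,\tau)=e^{-n}$. The same lemma gives (i), and also $u_H\le u_n$. At a point with $u<u_n$ and $v\ge\tau$, the radius exceeds $e^{-n}$. Hence every visible sphere of radius less than $\ell$ has $v<\tau$, and (ii) follows from (5.2). ∎

*Proof of Theorem* 5.2. For $h=0$ the bound (5.4) holds for all $n$. By the Borel–Cantelli lemma, almost surely only finitely many of the events $\mathcal B_n$ occur.

If $v_*=\infty$, the development is regular, as in the preceding proof. If $v_*<\infty$, then $\tau_n\le v_*$, and (5.10) holds for all large $n$. Since $U$ is nonincreasing on $[v_*,\infty)$,

$$U(v_*+1/n)\le U(\tau_n+1/n)<v_*$$

for all large $n$. Thus $U(v)<v_*$ for every $v>v_*$, which is (B). ∎

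## References

[1] J. F. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, *Invent. Math.* **140** (2000), 351–398.

[2] X. An and H. K. Tan, A proof of weak cosmic censorship conjecture for the spherically symmetric Einstein-Maxwell-charged scalar field system, arXiv:2402.16250.

[3] M. W. Choptuik, Universality and scaling in gravitational collapse of a massless scalar field, *Phys. Rev. Lett.* **70** (1993), 9–12.

[4] D. Christodoulou, The problem of a self-gravitating scalar field, *Comm. Math. Phys.* **105** (1986), 337–361.

[5] D. Christodoulou, A mathematical theory of gravitational collapse, *Comm. Math. Phys.* **109** (1987), 613–647.

[6] D. Christodoulou, The formation of black holes and singularities in spherically symmetric gravitational collapse, *Comm. Pure Appl. Math.* **44** (1991), 339–373.

[7] D. Christodoulou, Bounded variation solutions of the spherically symmetric Einstein-scalar field equations, *Comm. Pure Appl. Math.* **46** (1993), 1131–1220.

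[8] D. Christodoulou, Examples of naked singularity formation in the gravitational collapse of a scalar field, *Ann. of Math.* **140** (1994), 607–653.

[9] D. Christodoulou, The instability of naked singularities in the gravitational collapse of a scalar field, *Ann. of Math.* **149** (1999), 183–217.

[10] D. Christodoulou, On the global initial value problem and the issue of singularities, *Class. Quantum Grav.* **16** (1999), A23–A35.

[11] S. Cicortas, Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in 2+1 dimensions, arXiv:2605.19143.

[12] M. Dafermos, Spherically symmetric spacetimes with a trapped surface, *Class. Quantum Grav.* **22** (2005), 2221–2232.

[13] C. Kehle, Diophantine approximation as cosmic censor for Kerr–AdS black holes, *Invent. Math.* **227** (2022), 1169–1321.

[14] M. Ledoux, Isoperimetry and Gaussian analysis, in *Lecture Notes in Math.* **1648**, Springer, 1996, 165–294.

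[15] J. Li, Interior instability of naked singularities of a scalar field, arXiv:2508.07655.

[16] J. Li and J. Liu, Instability of spherical naked singularities of a scalar field under gravitational perturbations, arXiv:1710.02422.

[17] J. Liu and J. Li, A robust proof of the instability of naked singularities of a scalar field in spherical symmetry, *Comm. Math. Phys.* **363** (2018), 561–578.

[18] B. B. Mandelbrot and J. W. Van Ness, Fractional Brownian motions, fractional noises and applications, *SIAM Rev.* **10** (1968), 422–437.

[19] R. Penrose, Gravitational collapse: the role of general relativity, *Riv. Nuovo Cimento* **1** (1969), 252–276.

[20] L. D. Pitt, Local times for Gaussian vector fields, *Indiana Univ. Math. J.* **27** (1978), 309–330.

[21] J. Singh, High regularity waves on self-similar naked singularity interiors: decay and the role of blue-shift, arXiv:2402.00062.

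[22] J. Singh and W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability, arXiv:2605.16095.

[23] W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results, arXiv:2605.16235.
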